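\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\fp}{\mathfrak p}\newcommand{\fP}{\mathfrak P}\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\inv}{inv}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Simple zeros for class groups in the division tower of a CM abelian variety of rank two}
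\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rational points on a CM elliptic curve $E/\Q$ force a zero of the characteristic polynomial of the class groups in the tower $K(E[\fp^\infty])$, where $\fp$ is a split prime of the CM field $K$. For curves of rank two we prove that this zero is simple if and only if $\Sha(E)[p^\infty]$ is finite. For a CM abelian variety of rank $r$ over $K$ we show, with no hypothesis on $\Sha$, that at least $\lfloor r/2\rfloor$ of the Jordan blocks at the corresponding zero have size one. The main tool is a $p$-adic algebraic subgroup theorem for semi-abelian varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rational points and class groups}
Let $E/\Q$ be an elliptic curve of rank $r$ with complex multiplication by the integers of an imaginary quadratic field $K$, and let $p=\fp\bar\fp$ split in $K$. The field $F_\infty=K(E[\fp^\infty])$ is the one studied by Coates and Wiles \cite{CW}. Its Galois group $\cG$ over $K$ acts on $E[\fp^\infty]$ by a character $\psi:\cG\hookrightarrow\Z_p^\times$.

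Let $X$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $F_\infty$. This is the inverse limit of the $p$-parts of the class groups in the tower. Write $X(\psi)$ for the generalized $\psi$-eigenspace of $\cG$ on the finite-dimensional space $X\otimes\Q_p$. Its dimension is the order of vanishing at $\psi$ of the characteristic polynomial of $X$.

Points on $E$ produce such zeros. If $P_1,P_2\in E(\Q)$ are independent, then
\begin{equation}\label{eq:w}
w=\log_E(P_2)\,P_1-\log_E(P_1)\,P_2\ \in E(\Q)\otimes\Q_p
\end{equation}
has $p$-adic logarithm zero, and its Kummer class cuts out an unramified extension of $F_\infty$. In this way one finds that $\dim X(\psi)\ge r-1$.

\subsection{The question}
Suppose that $r\geq1$.
\[
\text{Is $\dim X(\psi)=r-1$?}
\]
There are two ways in which this could fail. An infinite $\Sha(E)[p^\infty]$ would contribute further eigenvectors. Even if $\Sha(E)[p^\infty]$ is finite, $\cG$ might not act semisimply on $X(\psi)$. This note is about the second problem, which first arises when $r=2$.

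Semisimplicity is expected, because it follows from the finiteness of $\Sha$ and the conjectural non-degeneracy of a $p$-adic height pairing. The link between heights and orders of vanishing in this tower is due to Perrin-Riou \cite{PR1}; see also \cite{Ru,Ag}, and \cite{Wu} for fine Selmer groups in the cyclotomic tower. For $r\ge2$ the only evidence we know of is numerical and concerns individual primes, as in \cite{CLS}.

\subsection{A representative result}
We settle the semisimplicity problem in rank two.

\begin{thm}\label{thm:A}
Let $E/\Q$ be a CM elliptic curve of rank two as above, and let $p$ be any prime that splits in $K$. Then $X(\psi)$ has a Jordan block of size one. Moreover,
\[
\dim X(\psi)=1\quad\Longleftrightarrow\quad \Sha(E/\Q)[p^\infty]\ \text{is finite}.
\]
\end{thm}

Primes of bad reduction and $p=2$ are allowed. The result is a special case of Theorem~\ref{thm:main}, which treats CM abelian varieties of every dimension and rank. In rank at least three that theorem gives only a partial answer. The statements are in Section~\ref{s:statements}, the transcendence argument is in Section~\ref{s:subgroup}, and the deductions are in Section~\ref{s:proofs}.

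\subsection{Some additional context}
At the trivial character of a cyclotomic $\Z_p$-extension of an abelian field, Greenberg \cite{Gr} proved semisimplicity using the Baker--Brumer theorem. In other $\Z_p$-extensions it can fail there \cite{Ki}.

At a character such as $\psi$, logarithms of algebraic numbers are replaced by $p$-adic heights. Bertrand \cite{Be} proved that the height of a single non-torsion point on a CM elliptic curve is non-zero; see \cite[\S15]{Ba} for the state of the problem in rank two. Linear forms in logarithms do not reach the vector \eqref{eq:w}, whose coefficients are themselves logarithms. What we need is a statement like the six exponentials theorem, for a $2\times3$ matrix of logarithms on a non-split semi-abelian variety. A proof of the $p$-adic Schanuel conjecture has recently been announced (see \cite[\S1]{Bl}). That conjecture concerns the multiplicative group, and we make no use of it.

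\section{Main results: statements}\label{s:statements}

\subsection{The set-up}
Let $K\subset\Qb$ be an imaginary quadratic field in which $p$ splits. Let $A/K$ be an abelian variety with $\cO_L\subset\End_K(A)$, where $L$ is a CM field of degree $2\dim A$. Put
\[
r=\dim_L A(K)\otimes\Q .
\]
Fix a prime $\fP\mid p$ of $L$. For an $L\otimes\Q_p$-module $M$, write $M_\fP$ for its $\fP$-component. Let $\delta$ be the $\cO_{L,\fP}$-corank of $\Sha(A/K)[\fP^\infty]$.

The space $\Lie A$ is one-dimensional over $L$. So $(\Lie A\otimes_\Q\Q_p)_\fP$ is a line, and it lies over exactly one of the two primes of $K$ above $p$. Calling that prime $\fp$, we have
\begin{equation}\label{eq:lie}
\dim_{L_\fP}(\Lie A\otimes_KK_\fp)_\fP=1,\qquad (\Lie A\otimes_KK_{\bar\fp})_\fP=0 .
\end{equation}
Fix an embedding $\iota_p:\Qb\hookrightarrow\C_p$ inducing $\fp$.

Let $V=(V_pA)_\fP$, a line on which $G_K$ acts by a character $\psi$. Put $F_\infty=K(A[\fP^\infty])$ and $\cG=\Gal(F_\infty/K)$. The character $\psi$ is finitely ramified outside $p$, because $A$ has potentially good reduction \cite{ST}. It is finitely ramified at $\bar\fp$, because by \eqref{eq:lie} its Hodge--Tate weights there are zero \cite{Ta}. As $\psi$ has infinite order, class field theory gives $\cG\cong\Delta\times\Z_p$ with $\Delta$ finite. It also shows that a surjection
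\[
\lambda:\cG\to\Z_p,
\]
which we fix, is ramified at $\fp$ and nowhere else.

Define $X$ as in the introduction. By Iwasawa's theorem $X\otimes_{\Z_p}L_\fP$ is finite-dimensional. Let $X(\psi)$ be its generalized $\psi$-eigenspace. The \emph{Jordan blocks} of $X(\psi)$ are those of any $\gamma\in\cG$ with $\lambda(\gamma)=1$.

\subsection{Main results}

\begin{thm}\label{thm:main}
Suppose that $r\ge1$. Then $X(\psi)$ has exactly $r+\delta-1$ Jordan blocks, and at least $\lfloor r/2\rfloor$ of them have size one.
\end{thm}

\begin{cor}\label{cor:two}
If $r=2$, then $\dim X(\psi)=1$ if and only if $\Sha(A/K)[\fP^\infty]$ is finite.
\end{cor}

\begin{remark}
Theorem~\ref{thm:A} is the case $A=E_K$, $L=K$. Indeed, $E$ is isogenous over $\Q$ to its twist by $K$, so $r$ is the rank of $E(\Q)$. For the same reason, and because complex conjugation interchanges $\fp$ and $\bar\fp$, we have $\delta=0$ exactly when $\Sha(E/\Q)[p^\infty]$ is finite.
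\end{remark}

For a semi-abelian variety $G/\Qb$, the exponential is a rigid analytic homomorphism on a small ball in $\Lie G\otimes\C_p$. Let $G(\C_p)_f$ be the group of points having a non-zero multiple in its image. The inverse of the exponential extends uniquely to a homomorphism $\log:G(\C_p)_f\to\Lie G\otimes\C_p$. If $L$ acts on $G$ and $\sigma:L\hookrightarrow\Qb$ is an embedding, we write $\log_\sigma$ for the component of $\log$ in the $\sigma$-eigenspace.

Theorem~\ref{thm:main} rests on the following bound.

\begin{thm}\label{thm:logs}
Let $0\to T\to G\to A\to0$ be a semi-abelian variety over $\Qb$ with an action of $\cO_L$, where $2\dim A=[L:\Q]$ and $\dim T=m[L:\Q]$. Suppose that
\begin{itemize}
\item[(a)] $G$ has no non-trivial character,
\item[(b)] $\sigma$ occurs in $\Lie A$,
\item[(c)] $x_1,\dots,x_r\in G(\Qb)\cap G(\C_p)_f$ have $L$-linearly independent images in $A(\Qb)\otimes\Q$.
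\end{itemize}
Then the vectors $\log_\sigma x_1,\dots,\log_\sigma x_r$ span a $\C_p$-space of dimension
\[
\rho\ \ge\ \frac{r(m+1)}{r+m+1}.
\]
\end{thm}

The $\sigma$-eigenspace has dimension $m+1$. So for $r=m=2$ the theorem says that a certain $2\times3$ matrix has rank two. For $m=0$ it says that $\log_\sigma$ does not vanish on non-torsion points of $A$, which is a theorem of Burungale, Skinner and Wan \cite[Thm.~2.5]{BSW}.

\section{A $p$-adic algebraic subgroup theorem}\label{s:subgroup}

For a semi-abelian variety $G/\Qb$, let $b(G)$ be its first Betti number, so that $G[N]$ has order $N^{b(G)}$.

\begin{thm}\label{thm:AST}
Let $G/\Qb$ be a semi-abelian variety of dimension $d$, with an action of an order $\cO$ in a number field. Let $W\subset\Lie G$ be an $\cO$-stable $\Qb$-subspace, and let $\Gamma\subset G(\Qb)\cap G(\C_p)_f$ be a finitely generated $\cO$-module. Suppose that $W$ and $\log\Gamma$ lie in a $\C_p$-subspace $U\subset\Lie G\otimes\C_p$ of dimension $n$, with $0<n<d$.

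For a connected algebraic subgroup $H\subset G$, let $\eta(H)$ be the $\Z$-rank of the image of $\Gamma$ in $G/H$, and let $c(H)$ be the codimension of $W+\Lie H$ in $\Lie G$. Then there is an $\cO$-stable connected algebraic subgroup $H\ne G$ such that
\begin{equation}\label{eq:AST}
(d-n)\bigl(\eta(H)+b(G/H)\bigr)\le b(G)\,c(H).
\end{equation}
\end{thm}

This is a form of Waldschmidt's algebraic subgroup theorem \cite{Wa}. There a non-split extension is weighted by twice its dimension rather than by $b(G)$, and that weight is too large for the case $r=m=2$ of Theorem~\ref{thm:logs}. We therefore give a proof. It uses Laurent's interpolation determinants \cite{La}, Philippon's zero estimate, and the familiar device of passing to division points. The passage to a subgroup stable under endomorphisms plays the same role as in \cite[\S3]{BSW}.

\subsection{Preliminaries}\label{ss:prelim}
We use the standard compactification $\overline G$ of $G$; see \cite{Se} and \cite[\S\S2--3]{Ku}. The translation action and the multiplication maps extend to $\overline G$. There is an embedding $\overline G\subset\mathbb P^q$ whose absolute Weil height satisfies
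\[
h=h_1+h_2+O(1),\qquad h_i(ax)=a^ih_i(x)\quad(a\geq1,\ x\in G(\Qb)).
\]

We also use the following case of \cite[Th\'eor\`eme~2.1]{Ph}. All algebraic subgroups of $G_\C$ are defined over $\Qb$, so it can be stated over $\Qb$.

\begin{thm}[Philippon]\label{thm:Ph}
There is a constant $C$, depending only on $G\subset\mathbb P^q$, with the following property. Let $\Sigma\subset G(\Qb)$ be a finite set containing $0$. Suppose that a form of degree $D\ge1$, not identically zero on $G$, vanishes to order greater than $dD$ along $W$ at every sum of $d$ elements of $\Sigma$. Then there is a connected algebraic subgroup $H\ne G$ with
\[
\#\bigl((\Sigma+H)/H\bigr)\le C\,D^{c(H)} .
\]
\end{thm}

Choose a basis $\partial_1,\dots,\partial_t$ of $W$ and extend it to a basis $\partial_1,\dots,\partial_n$ of $U$. These invariant vector fields are regular on $\overline G$. Let $Z_0,\dots,Z_q$ be the projective coordinates and put $\xi_{lj}=Z_l/Z_j$. On the affine chart $Z_j\ne0$ of $\overline G$, each $\partial_a\xi_{lj}$ is a polynomial in $\xi_{0j},\dots,\xi_{qj}$. Fix such polynomials, with algebraic coefficients when $a\le t$. Let $C_0\ge1$ bound the $p$-adic absolute values of all their coefficients.

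Choose $\varpi\in\C_p^\times$ with $R=|\varpi|\le|p|/C_0$, so small that $\exp$ is rigid analytic on the ball $|z|\le R$ of $U$. Here the norm is the sup norm in the basis $\partial_a$.

Replacing $\Gamma$ by a multiple does not change $\eta$. So we may assume that $\Gamma$ is generated by points $\gamma_i=\exp z_i$, $1\le i\le s$, with $z_i\in U$ and $|z_i|\le|p|R$. Let $k$ be a number field over which $G$, the embedding, the $\gamma_i$, and the $\partial_a$ with $a\le t$ together with their polynomials are defined.

For a prime $N\ne p$ and an integer $e\geq1$, put
\[
\Sigma_N(e)=\Bigl\{x\in G(\Qb)\ :\ Nx=\sum_i n_i\gamma_i\ \text{ for some integers }\ 0\le n_i\le eN\Bigr\}.
\]
This set is stable under $\Gal(\Qb/k)$, and a sum of $d$ elements of $\Sigma_N(1)$ lies in $\Sigma_N(d)$. In the rest of this section, $C$ and $c$ denote positive constants independent of $N$.

\begin{lem}\label{lem:height}
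We have $h(x)\le C$ for all $x\in\Sigma_N(d)$.
\end{lem}

\begin{proof}
Write $x=y_0+y_1+\dots+y_s$ with $Ny_0=0$ and $Ny_i=n_i\gamma_i$. Then $h_j(y_0)=0$ and $h_j(y_i)=(n_i/N)^jh_j(\gamma_i)$, so each $h(y_i)$ is bounded. Since addition $G^{s+1}\to G$ is a morphism, $h(x)\le C(1+\sum_i h(y_i))$.
\end{proof}

\subsection{The determinant}

\begin{prop}\label{prop:det}
Let $\theta>b(G)/(d-n)$ and $D=\lfloor N^\theta\rfloor$. For every sufficiently large prime $N$ there is a form of degree $D$, not identically zero on $G$, that vanishes to order greater than $dD$ along $W$ at every point of $\Sigma_N(d)$.
\end{prop}

\begin{proof}
Choose monomials $\fm$ forming a basis of the degree $D$ part of the homogeneous coordinate ring of $\overline G$. Their number $\ell$ satisfies $cD^d\le\ell\le CD^d$. For each $x\in\Sigma_N(d)$ choose $i=i(x)$ with $Z_i(x)\ne0$. Consider the matrix with columns indexed by $\fm$, rows indexed by the pairs $(x,\kappa)$ with $\kappa\in\Z_{\ge0}^t$ and $|\kappa|\le dD$, and entries
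\[
\partial^\kappa\bigl(\fm/Z_{i(x)}^D\bigr)(x).
\]
We must show that its rank is less than $\ell$. Suppose instead that it has a non-zero $\ell\times\ell$ minor $\Theta$.

Let $k'/k$ be a finite Galois extension over which all points of $\Sigma_N(d)$ are rational. For a place $u$ of $k'$, let $|\cdot|_u$ extend the usual absolute value of $\Q$ below it, and put
\[
n_u=\frac{[k'_u:\Q_u]}{[k':\Q]},\qquad H_u(x)=\max_l|\xi_{l,i(x)}(x)|_u\ge1 .
\]
Then $\sum_un_u\log H_u(x)=h(x)$.

\smallskip
\emph{Step 1: a bound at every place.}
Each entry is the value at $x$ of a polynomial of degree at most $CD$ in the $\xi_{l,i(x)}$, obtained from a monomial by at most $dD$ differentiations. At an archimedean place the sum of the absolute values of its coefficients is at most $(CD)^{dD}$. At a finite place its coefficients are bounded by $B_u^{dD}$, where $B_u\geq1$ depends only on the place of $k$ below $u$ and equals $1$ for almost all of these. Hence
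\begin{equation}\label{eq:trivial}
\log|\Theta|_u\le \ell\beta_u+CD\sum_{\text{rows}}\log H_u(x),
\qquad \beta_u\ge0,\quad \sum_un_u\beta_u\le CD\log D .
\end{equation}

\smallskip
\emph{Step 2: a bound at the place given by $\iota_p$.}
Write $H_p$ for $H_u$ at this place. For each $\tau\in G[N]$ choose $j=j(\tau)$ with $|\xi_{lj}(\tau)|\le1$ for all $l$. If $f$ is a monomial in $\xi_{0j},\dots,\xi_{qj}$ and $\nu\in\Z_{\ge0}^n$, then
\[
f_{\tau,\nu}:=\frac{\partial^\nu f(\tau)}{\nu!}
\quad\text{satisfies}\quad
|f_{\tau,\nu}|\le(C_0/|p|)^{|\nu|}\le R^{-|\nu|}.
\]
So $f_\tau(z)=\sum_\nu f_{\tau,\nu}z^\nu$ converges, and is bounded by $1$, on the ball $|z|<R$ of $U$.

The series $(\xi_{lj})_\tau$ define a rigid analytic map from this ball to $\mathbb P^q$. It agrees near $0$ with $z\mapsto\tau+\exp z$, and therefore on the whole ball. Thus $f(\tau+\exp z)=f_\tau(z)$ for $|z|<R$.

Let $x\in\Sigma_N(d)$. Since $N$ is a $p$-adic unit, we can write
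\[
x=\tau+\exp z,\qquad \tau\in G[N],\quad z=N^{-1}\sum_an_az_a\in U,\quad |z|\le|p|R .
\]
Put $i=i(x)$, $j=j(\tau)$ and $f=\fm/Z_j^D$, so that $\fm/Z_i^D=f\,\xi_{ij}^{-D}$. We have $\max_l|\xi_{lj}(x)|=1$, and so $|\xi_{ij}(x)|^{-1}=H_p(x)$. It follows that the derivatives of $\xi_{ij}^{-D}$ at $x$ of order at most $dD$ are bounded by $C_0^{dD}H_p(x)^{(d+1)D}$. Moreover, for $|\kappa'|\le dD$,
\[
\partial^{\kappa'}f(x)=\sum_{\nu\ge\kappa'}\frac{\nu!}{(\nu-\kappa')!}\,z^{\nu-\kappa'}f_{\tau,\nu},
\qquad |z^{\nu-\kappa'}|\,R^{-|\nu|}\le(|p|R)^{-dD}\,|p|^{|\nu|}.
\]
By Leibniz's rule, the row $(x,\kappa)$ is therefore a convergent sum $\sum_\nu a_\nu\,\mathbf r_{\tau,\nu}$, where
\[
\mathbf r_{\tau,\nu}=\bigl(\varpi^{|\nu|}(\fm/Z_j^D)_{\tau,\nu}\bigr)_\fm,
\qquad |a_\nu|\le C^DH_p(x)^{(d+1)D}|p|^{|\nu|}.
\]
The vector $\mathbf r_{\tau,\nu}$ has entries of absolute value at most $1$, and it depends only on $(\tau,\nu)$.

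Expand $\Theta$ multilinearly in its rows. A term vanishes unless its $\ell$ pairs $(\tau,\nu)$ are distinct. Put
\[
J=\bigl\lfloor(\ell/2N^{b(G)})^{1/n}\bigr\rfloor .
\]
There are at most $N^{b(G)}J^n\le\ell/2$ pairs with $|\nu|<J$. So every non-zero term has $\sum|\nu|\ge\ell J/2$, and
\begin{equation}\label{eq:good}
\log|\Theta|_p\le C\ell D+(d+1)D\sum_{\text{rows}}\log H_p(x)-\tfrac12\ell J\log p .
\end{equation}

\smallskip
\emph{Step 3: the product formula.}
For $g\in\Gal(k'/k)$, the conjugate $g\Theta$ is a minor of the same kind, formed at the points $gx\in\Sigma_N(d)$. Step 2 applies to it with the same constants. Hence \eqref{eq:good} holds at every place $u$ of $k'$ above the place of $k$ defined by $\iota_p$. These places have total weight at least $1/[k:\Q]$.

Use \eqref{eq:good} at these places and \eqref{eq:trivial} at all others. By Lemma~\ref{lem:height},
\[
0=\sum_un_u\log|\Theta|_u\le C\ell D\log D-c\,\ell J .
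\]
On the other hand $J\ge cD\,(D^{d-n}/N^{b(G)})^{1/n}\ge cDN^\varepsilon$ for large $N$, where $\varepsilon=(\theta(d-n)-b(G))/n>0$. This is a contradiction when $N$ is large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:AST}}
Put $\theta_0=b(G)/(d-n)$ and
\[
\phi_\theta(H)=\eta(H)+b(G/H)-\theta\,c(H).
\]
The triple $(\eta(H),b(G/H),c(H))$ takes only finitely many values.

Let $\theta>\theta_0$. Since a connected subgroup $H$ is divisible, the image of $\Sigma_N(1)$ in $G/H$ is the full preimage under $[N]$ of the image of $\{\sum n_i\gamma_i:0\le n_i\le N\}$. It thus has at least $N^{b(G/H)+\eta(H)}$ elements. Proposition~\ref{prop:det} and Theorem~\ref{thm:Ph} give, for each large $N$, a subgroup $H\ne G$ with $N^{\phi_\theta(H)}\le C$. Hence $\phi_\theta(H)\le0$ for some $H\ne G$.

Such an $H$ has $c(H)>0$, because $b(G/H)>0$. Applying the above with a slightly smaller $\theta$, we see that the minimum of $\phi_\theta$ is negative for every $\theta>\theta_0$.

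The function $\phi_\theta$ is submodular:
\[
\phi_\theta(H+H')+\phi_\theta\bigl((H\cap H')^0\bigr)\le\phi_\theta(H)+\phi_\theta(H').
\]
Indeed, this holds with equality for $b(G/H)$, and it holds for $\eta$ and for $-c$ by linear algebra in $G(\Qb)\otimes\Q$ and in $\Lie G$. So a sum of minimizers of $\phi_\theta$ is a minimizer, and there is a largest minimizer $H_\theta$. As $\phi_\theta(G)=0$, we have $H_\theta\ne G$.

A non-zero $a\in\cO$ is an isogeny of $G$ preserving $W$ and $\Gamma\otimes\Q$. Hence $aH_\theta$ is a minimizer of the same dimension, and $aH_\theta=H_\theta$.

Finally let $\theta$ decrease to $\theta_0$ along a sequence on which the triple attached to $H_\theta$ is constant. Any of these $H_\theta$ has $\phi_{\theta_0}(H_\theta)\le0$, which is \eqref{eq:AST}. \qed

\section{Proofs of the main results}\label{s:proofs}

\subsection{Proof of Theorem~\ref{thm:logs}}
We may assume that $\rho<m+1$. Let $\Gamma$ be the $\cO_L$-module generated by the $x_i$. Let $W\subset\Lie G$ be the sum of the eigenspaces of $L$ other than the $\sigma$-eigenspace, and let $U$ be spanned by $W$ and the $\log_\sigma x_i$. Then $W\neq0$, since $\bar\sigma$ occurs in $\Lie T$ or $\dim A>1$, unless $G=A$ is an elliptic curve. In that case the assertion is only that $\log x_1\ne0$, which is clear.

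Since $\cO_L$ acts on the $\sigma$-eigenspace by scalars, $U$ contains $\log\Gamma$. We also have $d-n=m+1-\rho$. Let $H$ be given by Theorem~\ref{thm:AST}, and put $G'=G/H$.

The abelian quotient of $G'$ is a quotient of $A$ on which $L$ acts. Its first homology is an $L$-vector space, so it is either zero or isogenous to $A$. It is not zero, for then $G'$ would be a non-trivial torus, contrary to (a). The toric part of $G'$ has dimension $m'[L:\Q]$ for some $m'\le m$. Using (b) and (c), we find
\[
b(G')=(1+m')[L:\Q],\qquad c(H)=1+m',\qquad \eta(H)=r[L:\Q].
\]
As $b(G)=(1+m)[L:\Q]$, inequality \eqref{eq:AST} gives
\[
m+1-\rho\ \le\ (m+1)\,\frac{1+m'}{r+1+m'}\ \le\ \frac{(m+1)^2}{r+m+1}.
\]
This is the stated bound. \qed

\subsection{From class groups to Galois cohomology}
We return to $A/K$. All cohomology is continuous. For a Galois module $M$, let $\Sha^1(M)\subset H^1(K,M)$ be the subgroup of classes that are trivial at every place. Put
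\[
M_\epsilon=M\otimes_{\Q_p}\Q_p[\epsilon]/(\epsilon^2),
\]
where $G_K$ acts on the second factor by $1+\epsilon\lambda$. Note that $H^0(K_v,V)=0$ for every finite place $v$, because $A(K_v)$ has finite torsion.

\begin{lem}\label{lem:blocks}
The number of Jordan blocks of $X(\psi)$ is $\dim\Sha^1(V)$. The number of blocks of size one is the dimension of the cokernel of $\Sha^1(V_\epsilon)\to\Sha^1(V)$.
\end{lem}

\begin{proof}
Let $M$ be $V$ or $V_\epsilon$, and let $v$ be a finite place. The decomposition group $\cG_v\subset\cG$ contains an element $g$ with $\psi(g)\ne1$, so $g-1$ is invertible on $M$. As $\cG$ is abelian, $H^i(\cG,M)=H^i(\cG_v,M)=0$ for all $i$.

By inflation and restriction, $\Sha^1(M)$ is thus the group of $\cG$-equivariant homomorphisms $G_{F_\infty}\to M$ that vanish on all decomposition groups. Such a homomorphism factors through $X$. Conversely, $\cG_v$ acts trivially on a decomposition group in $X$ above $v$, so an equivariant map $X\to M$ sends that group into $M^{\cG_v}=0$. Therefore
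\[
\Sha^1(M)=\Hom_\cG(X,M).
\]
Each Jordan block of $X(\psi)$ has a one-dimensional space of maps to $V$. A non-zero such map lifts to $V_\epsilon$ exactly when the block has size at least two.
\end{proof}

We recall the local Kummer maps of a semi-abelian variety $G/K$ on a compact subgroup of $G(K_v)$. If $v\nmid p$, the map to $H^1(K_v,V_pG)$ is zero, because the subgroup has an open $p$-divisible subgroup. If $v\mid p$, it equals $e_v\circ\log$ for a $\Q_p$-linear map
\[
e_v:\Lie G\otimes_KK_v\to H^1(K_v,V_pG).
\]
The map $e_v$ is functorial in $G$, and it is injective when $G$ is an abelian variety.

The Selmer group $\Sel(V)\subset H^1(K,V)$ has dimension $r+\delta$ and contains $A(K)\otimes_{\cO_L}L_\fP$. By \eqref{eq:lie}, its local conditions are zero at every $v\ne\fp$, and the one at $\fp$ is a line. So $\Sha^1(V)$ is the kernel of the map from $\Sel(V)$ to that line.

Choose $\sigma:L\hookrightarrow\Qb$ such that $\iota_p\sigma$ induces $\fP$. By \eqref{eq:lie}, $\sigma$ occurs in $\Lie A\otimes_K\Qb$. Theorem~\ref{thm:logs} with $m=0$ shows that the map to the line is non-zero on $A(K)\otimes_{\cO_L}L_\fP$ when $r\ge1$. Hence
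\begin{equation}\label{eq:dims}
\dim\Sha^1(V)=r+\delta-1,\qquad \dim\mathcal F=r-1,
\end{equation}
where $\mathcal F=\Sha^1(V)\cap\bigl(A(K)\otimes_{\cO_L}L_\fP\bigr)$.

\subsection{Lifting the rational points}
Choose a free $\cO_L$-submodule $Y\subset A^\vee(K)$ of rank $r$. The inclusion of $Y$ classifies an extension
\[
0\to T\to G\to A\to0
\]
over $K$, where $T$ is the split torus with character group $Y$. The action of $\cO_L$ lifts to $G$. Since $Y\to A^\vee$ is injective, $G$ has no non-trivial character over $\Qb$. Put $Y^*=\Hom(Y,\Q)$.

Let $v$ be a finite place and let $B\subset G(K_v)$ be a compact open subgroup. Its image is open in the compact group $A(K_v)$, so $B\cdot T(K_v)$ has finite index in $G(K_v)$. Consequently the valuation $T(K_v)\to Y^*$ extends uniquely to a locally constant homomorphism
\[
\val_v:G(K_v)\to Y^* .
\]
It is $\cO_L$-equivariant, it kills every compact subgroup, and its kernel is compact. A given point of $G(K)$ is integral at almost all $v$, and so is killed by almost all $\val_v$. Set
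\[
\Gamma=\{x\in G(K):\val_v(x)=0\ \text{ for all finite }v\}.
\]

The map $G(K)\to A(K)$ is onto by Hilbert's Theorem 90. The valuations identify $T(K)\otimes\Q$ with $\bigoplus_vY^*$, because the class group and the unit group of $K$ are finite. Hence $\Gamma\otimes\Q\cong A(K)\otimes\Q$. Through this isomorphism, the logarithm of $G$ at $\fp$ defines an $L_\fP$-linear map
\[
\cL:A(K)\otimes_{\cO_L}L_\fP\longrightarrow(\Lie G\otimes_KK_\fp)_\fP .
\]

After extending scalars along $\iota_p\sigma$, the map $\cL$ becomes $\log_\sigma$. Theorem~\ref{thm:logs} with $m=r$ shows that its rank is at least $r(r+1)/(2r+1)$, which exceeds $r/2$. Thus
\begin{equation}\label{eq:rank}
\operatorname{rank}\cL\ge\lfloor r/2\rfloor+1 .
\end{equation}

\subsection{A reciprocity argument}
The next computation is the one that underlies the cohomological construction of $p$-adic heights \cite{PR2,Ne}. We carry it out directly.

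\begin{prop}\label{prop:rec}
If $w\in\mathcal F$ lies in the image of $\Sha^1(V_\epsilon)$, then $\cL(w)=0$.
\end{prop}

\begin{proof}
Put $M=(V_pG)_\fP$ and $M_0=(V_pT)_\fP\cong L_\fP(1)^r$, so that $0\to M_0\to M\to V\to0$ is exact. Viewed in $\Gamma\otimes_{\cO_L}L_\fP$, the vector $w$ has a Kummer class $\tilde w\in H^1(K,M)$. Let $w_\epsilon\in\Sha^1(V_\epsilon)$ lift $w$. Choose a finite set $S$ of places, containing those above $p\infty$, outside which $M$, $\tilde w$ and $w_\epsilon$ are unramified. We work in the cohomology of $G_{K,S}$.

Let $M'=M\times_VV_\epsilon$. The classes $\tilde w$ and $w_\epsilon$ have the same image in $H^1(G_{K,S},V)$, so they come from one class $y\in H^1(G_{K,S},M')$. There are exact sequences
\begin{gather}
0\to M_0\xrightarrow{\ \epsilon\ }M_\epsilon\to M'\to0,\label{eq:seq1}\\
0\to M_0\to M'\to V_\epsilon\to0.\label{eq:seq2}
\end{gather}
Let $\omega\in H^2(G_{K,S},M_0)$ be the coboundary of $y$ for \eqref{eq:seq1}.

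Let $v\in S$ be finite. Since $w_\epsilon$ is trivial at $v$, sequence \eqref{eq:seq2} shows that $y_v$ is the image of a class $t_v\in H^1(K_v,M_0)$. The pullback of \eqref{eq:seq1} along $M_0\to M'$ is the extension $(M_0)_\epsilon$, whose coboundary is cup product with $\lambda$. So $\omega_v=\lambda\cup t_v$. The local invariants of $\omega$ sum to zero, and $K$ has no real place. Hence
\begin{equation}\label{eq:sum}
\sum_{v\in S}\inv_v(\lambda\cup t_v)=0 .
\end{equation}

The class $t_v$ maps to $\tilde w_v$ in $H^1(K_v,M)$. This determines it, because $H^0(K_v,V)=0$. We now evaluate the terms of \eqref{eq:sum}, using that $\Gamma$ lies in the compact subgroup $\ker\val_v$ of $G(K_v)$.

If $v\nmid p$, then $\tilde w_v=0$, and so $t_v=0$.

If $v\mid p$, then $\tilde w_v=e_v(\log_vw)$ with $\log_vw\in(\Lie G\otimes_KK_v)_\fP$. The image of $\log_vw$ in $\Lie A\otimes_KK_v$ is zero, since $w$ is locally trivial and $e_v$ is injective for $A$. Thus $\log_vw\in(\Lie T\otimes_KK_v)_\fP$, and $t_v$ is the Kummer class of the element of $T(\cO_{K,v})\otimes_{\cO_L\otimes\Z_p}L_\fP$ with this logarithm. (For $p$-adic coefficients we take the pro-$p$ completion of $T(\cO_{K,v})$.)

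By local class field theory, $\inv_v(\lambda\cup t_v)$ is obtained, up to sign, by applying $\lambda$ to this element through the reciprocity map. At $\bar\fp$ the character $\lambda$ is unramified, so this term is zero. At $\fp$ it is ramified, so on $\cO_{K,\fp}^\times=\Z_p^\times$ it is a non-zero multiple of the $p$-adic logarithm. Hence \eqref{eq:sum} says that $\cL(w)=\log_\fp w=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The number of blocks is given by Lemma~\ref{lem:blocks} and \eqref{eq:dims}. Let $\mathcal I\subset\Sha^1(V)$ be the image of $\Sha^1(V_\epsilon)$. By Proposition~\ref{prop:rec} and \eqref{eq:rank},
\[
\dim(\mathcal F\cap\mathcal I)\le\dim\ker\cL\le r-1-\lfloor r/2\rfloor .
\]
Since $\dim\mathcal F=r-1$, the codimension of $\mathcal I$ in $\Sha^1(V)$ is at least $\lfloor r/2\rfloor$. By Lemma~\ref{lem:blocks}, this codimension is the number of blocks of size one.

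When $r=2$ there are $1+\delta$ blocks, and one of them has size one. This gives Corollary~\ref{cor:two}, and with it Theorem~\ref{thm:A}. \qed

\section{Complements}

\subsection{Relation with $p$-adic heights}
For $w\in\mathcal F$, the vector $\cL(w)$ lies in $(\Lie T\otimes_KK_\fp)_\fP$, so it is a linear form on $Y$. Up to normalization it is $Q\mapsto\langle w,Q\rangle_\lambda$, where $\langle\ ,\ \rangle_\lambda$ is the $p$-adic height pairing attached to $\lambda$. We did not use this interpretation above. In these terms, \eqref{eq:rank} for $r=2$ says that the vector \eqref{eq:w} is not in the left kernel of the pairing. This is weaker than non-degeneracy, but it is all that the class groups require.

\subsection{What remains open}
We do not prove that any $p$-adic regulator of rank two is non-zero. In particular, the problem posed in \cite[Problem~15.1]{Ba} is untouched.

The choice of tower matters. In \eqref{eq:sum} only the place $\fp$ contributes, whereas for the cyclotomic $\Z_p$-extension both places above $p$ would contribute. Our argument does not cover that case.

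Finally, when $r\ge3$ and $\delta=0$, Theorem~\ref{thm:main} leaves the sizes of $\lfloor(r-1)/2\rfloor$ of the $r-1$ blocks undetermined. They are all expected to be one.

\end{document}
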